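\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fct}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\der}{\mathrm{der}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
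\newcommand{\GL}{\mathrm{GL}}

\title{Endoscopic transfer in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Langlands--Shelstad transfer conjecture for a connected reductive group $G$ over a local field of characteristic $p>0$, provided that $p$ is odd and good for $G$. The group, its endoscopic group and their maximal tori may all be wildly ramified. We also prove the fundamental lemma for the whole spherical Hecke algebra in every positive characteristic, and we show, under standard hypotheses on $p$, that endoscopic transfer on Lie algebras commutes with the Fourier transform. The method is to construct a single function that serves as a transfer over a sequence of increasingly ramified fields of characteristic zero.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the transfer conjecture of Langlands and Shelstad \cite{LS87,LS90}. Let us recall what it says. Let $G$ be a connected reductive group over a non-archimedean local field $F$ and let $H$ be an endoscopic group of $G$. The conjecture asks, for each $f\in\Cc(G(F))$, for a test function $f^H$ on $H(F)$, or on a central extension of it, whose stable orbital integrals are
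\begin{equation}\label{eq:intro}
\SO_{\gamma_H}(f^H)=\sum_\gamma\Delta(\gamma_H,\gamma)\,O_\gamma(f)
\end{equation}
at all strongly $G$-regular $\gamma_H$. Here $\Delta$ is the transfer factor. The local Langlands conjecture is formulated in these terms, since the endoscopic character identities compare the characters of an $L$-packet at $f$ with a stable character at $f^H$.

The regular supercuspidal representations of Kaletha \cite{Kal19} show why one wants the conjecture in positive characteristic. They are classified in \cite{Kal19} over local fields of any characteristic, when the residual characteristic is odd and good for $G$. The rigid inner forms needed to parameterize their $L$-packets have been extended to function fields by Dillery \cite{Dil23}. The character identities, which certify that these packets are the right ones, are proved in \cite[\S6.3]{Kal19} and \cite{FKS23} in characteristic zero. As identities of distributions they presuppose \eqref{eq:intro}, and their proof rests on the compatibility of \eqref{eq:intro} with the Fourier transform on the Lie algebra.

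In characteristic zero both statements are theorems, by the work of Waldspurger \cite{Wal97,Wal06} and Ng\^o \cite{Ngo10}. So is the fundamental lemma for the spherical Hecke algebra, by a reduction due to Hales \cite{Hal95}. In characteristic $p$ the general results known to us require $p$ to be large. Gordon and Hales \cite{GH16} obtain transfer from motivic integration, for $p$ beyond a bound that the method does not make explicit. The fundamental lemma for the Hecke algebra is proved for large $p$ in \cite{CCH19} and \cite{Wan24}. Certain cases attached to $\GL_n$ have been treated for all $p$ by means of close local fields, see \cite{HL06}.

The main result of this paper, Theorem \ref{thm:main}, is that \emph{the transfer conjecture holds over every local field of odd characteristic $p$, for every connected reductive group for which $p$ is good.} It thus holds for all groups of classical type when $p\geq3$, and for all groups when $p\geq7$. The second result, Theorem \ref{thm:fl}, is that \emph{the fundamental lemma for the spherical Hecke algebra holds in every positive characteristic.} The third, Theorems \ref{thm:lie} and \ref{thm:fourier}, is that \emph{transfer on Lie algebras exists and commutes with the Fourier transform}, for the standard groups of Definition \ref{dfn:std}. We do not settle the transfer conjecture for $p=2$, and for odd bad $p$ we obtain it only under a condition on the support of $f$. We do not discuss twisted endoscopy or the character identities themselves.

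Our starting point is the principle of Deligne \cite{Del84} and Kazhdan \cite{Kaz86} that $F$ is a limit of fields $F_i$ of characteristic zero. A function $f$ on $G(F)$ has counterparts $f_i$ on $G(F_i)$, and each regular orbital integral of $f$ equals the corresponding one of $f_i$ for large $i$. Once the same is known for transfer factors, the fundamental lemma follows, because there $f^H$ is given in advance. The transfer conjecture does not follow. Each $f_i$ has a transfer, but its level may grow with $i$. Indeed, the proof in characteristic zero goes through the exponential map, whose domain shrinks to a point in the limit. What we have to find is one function $f^H$ on $H(F)$ such that $f^H_i$ is a transfer of $f_i$ for almost all $i$. We call this a \emph{uniform} transfer.

Two things stand in the way of the usual descent argument. The group $G$ can have infinitely many conjugacy classes of maximal tori, and the semi-simple part of an element $x\in G(F)$ can be defined only over an inseparable extension. These are also the difficulties met in the study of characters in \cite{AGKS26}, and both occur in good characteristic. We deal with them by descending to the centralizer of $x^N$ for a large power $N$ of $p$. This element is semi-simple and rational. For odd $p$, all characters that enter the transfer factor can be chosen with order dividing a fixed integer prime to $p$, simultaneously for all tori. When $N$ is congruent to $1$ modulo this integer, these characters do not distinguish an element from its $N$-th power. The limit formula of \cite{LS90} then becomes an identity on a neighborhood of $x$ that depends neither on the torus nor on $i$. A related use of $p$-power maps, one torus at a time, is made in \cite{Hal93} and \cite[Lemma 6.3.3]{Kal19}.

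Descent leaves us with the elements whose semi-simple part is central. On the Lie algebra we reach them with the Fourier transform, which preserves the space of functions that have a uniform transfer. A distribution annihilating that space is therefore so concentrated, together with its Fourier transform, that it must vanish. This use of the Fourier transform goes back to \cite{Wal97}. Its combination with the Weil representation, as in \cite{AG09}, follows Zhang's proof of the Jacquet--Rallis transfer \cite{Zha14}. Inseparable elements are handled by a different argument, which exploits an isotropic part of the center of the Lie algebra. Finally we pass to the group by an algebraic substitute for the logarithm, a variant of the maps of Bardsley and Richardson \cite{BR85} that is centered at an inseparable point. We use neither Shalika germs nor local integrability theorems in positive characteristic, for which see \cite{CGH14,Tsa26}.

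The paper is arranged as follows. Section \ref{sec:tf} reviews transfer factors and states the three results in characteristic zero that we use. Section \ref{sec:pass} compares $F$ with the fields $F_i$ and proves the fundamental lemma. Section \ref{sec:desc} carries out the descent, for groups and Lie algebras at once. Section \ref{sec:lie} treats Lie algebras and Section \ref{sec:grp} treats groups.

\section{Notation and assumptions}

\subsection{Assumptions on the ground field}

The letter $F$ denotes the local field $\mathbb{F}_q((\varpi))$ of characteristic $p$, and $k$ denotes a non-archimedean local field of residual characteristic $p$ and of either characteristic. We write $k^s\subset\bar k$ for a separable and an algebraic closure, $\Gamma$ for the Galois group and $W_k$ for the Weil group. The normalized absolute value of $k$ is extended to $\bar k$.

In Sections \ref{sec:tf} and \ref{sec:pass} the prime $p$ is arbitrary unless we say otherwise. It is odd from Section \ref{sec:desc} on, and in all statements about Lie algebras. An odd prime is bad for $G$ only if it is $3$ and $G$ has a factor of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, or if it is $5$ and $G$ has a factor of type $E_8$. Otherwise it is good.

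\subsection{Further notation}\label{sub:not}

Let $G$ be a connected reductive group over $k$. The groups $G_\der$, $G_\scn$, $G_\ad$ have their usual meaning, and Lie algebras are denoted by Gothic letters. Let $T$ be the universal maximal torus of $G$ over $k^s$, with roots $R$, Weyl group $\Omega$, and the Galois action $\sigma\mapsto\sigma_G$ that preserves the positive roots. Every maximal torus of $G$ is identified with $T$ over $k^s$, canonically up to $\Omega$.

We write $\X_G$ for $G$ (the \emph{group case}) or for $\fg$ (the \emph{Lie case}). For $t\in\X_T$ and $\alpha\in R$ we put $t_\alpha=\alpha(t)-1$ in the group case and $t_\alpha=d\alpha(t)$ in the Lie case, and $D_G(t)=\prod_\alpha t_\alpha$. Let $\fc_G$ be the $k$-form of $\X_T/\Omega$ given by $\sigma_G$, and let $\ch:\X_G\to\fc_G$ be the adjoint quotient map. All of this makes sense for reductive group schemes over a ring, in which $2$ should be invertible in the Lie case \cite[\S4.2]{BC22}.

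An element $\gamma\in\X_G(k)$ is strongly regular if its centralizer is a maximal torus $S$. Its stable class is then $(G/S)(k)$. A Chevalley basis gives an invariant volume form on $G/S$, unique up to sign, and together with a basis of $X^*(S)$ it gives one on $G$ and on $\fg$. We use the measures attached to these forms, except that Fourier transforms are taken with respect to self-dual measures. On the stable class of $\gamma$ we let $\mu$ be $|D_G(\gamma)|^{1/2}$ times this measure, and we put $\SO_\gamma(f)=\int f\,d\mu$.

\begin{dfn}\label{dfn:std}
A connected reductive $F$-group $G$ is \emph{standard} if $p$ is odd and good for $G$, does not divide $|\pi_1(G_\der)|$, and we are given a perfect symmetric bilinear form $b$ on $X_*(T)\otimes\Z_{(p)}$ that is invariant under $\Omega$ and $\Gamma$.
\end{dfn}

For odd $p$ all forms of $\GL_n$ are standard. So are the absolutely simple simply connected groups not of type $A$ for which $p$ is good. Products and Weil restrictions of standard groups are standard.

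\begin{fct}\label{fct:std}
Let $G$ be standard.
\begin{enumerate}
\item The form $b$ extends to a perfect invariant form $B$ on $\fg$, which comes from a form on the Chevalley Lie algebra over $\Z_{(p)}$.
\item The center of $G$ is smooth, and its Lie algebra $\fz$ satisfies $\fz^\perp=\fg_\der=\fg_\scn$.
\item The centralizer in $G$ of a semi-simple element of $\fg(F)$ is connected and becomes a Levi subgroup over $\bar F$. It is standard for the same $b$.
\end{enumerate}
\end{fct}
\begin{proof}
Invariance gives $b(\alpha^\vee,-)=b_\alpha\alpha$ with $b_\alpha=b(\alpha^\vee,\alpha^\vee)/2$. This is a unit, because $\alpha^\vee$ is non-zero modulo $p$. In characteristic zero $b$ has a unique invariant extension, and it pairs opposite Chevalley root vectors to $b_\alpha$. This proves the first point. The isomorphism given by $b$ matches the coroot lattice with the root lattice over $\Z_{(p)}$, so both are direct summands, and the second point follows. The third is \cite[Theorem 3.14]{Ste75}, together with the fact that the quotient of the root lattice by the span of a closed subsystem has no $p$-torsion when $p$ is good \cite[I.4]{SS70}.
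\end{proof}

\section{Transfer factors}\label{sec:tf}

\subsection{Review of the definition}\label{sub:def}

An endoscopic datum $\fe$ for $G$ provides an element $s\in\widehat T$, the root system $R_H=\{\alpha\in R\mid\alpha^\vee(s)=1\}$ with Weyl group $\Omega_H$, and a Galois action $\sigma_H\in\Omega\sigma_G$ on $T$ that fixes $s$ and preserves the positive roots in $R_H$. These define a quasi-split group $H$ and a finite morphism $\fc_H\to\fc_G$.

In the group case we include in $\fe$ an $L$-embedding $\xi:{}^LH\to{}^LG$. One exists if $G_\der$ is simply connected \cite[Proposition 1]{Lan79}. For general data the transfer factor is defined on a $z$-extension $G_1$ of $G$ \cite[\S4.4]{LS87}. To transfer $f$ one writes it as the push-forward of a test function on $G_1(F)$, transfers that function, and integrates the result against a character of the central torus. It is therefore enough to prove the transfer conjecture when $G_\der$ is simply connected.

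In the Lie case we allow $\fe$ to be any endoscopic datum for $G_\scn$, and still let $H$ be the quasi-split group defined by $(T,R_H,\sigma_H)$. If $G$ is standard then so is $H$, for the same $b$, because $R_H^\vee$ is a closed subsystem of $R^\vee$ and $p$ is good.

A $k$-isomorphism $\iota:S_H\to S$ between maximal tori of $H$ and $G$ is \emph{admissible} if it becomes the identity of $T$ under suitable identifications. Elements $\gamma_H$ and $\gamma$ are \emph{related} if $\gamma=\iota(\gamma_H)$ is strongly regular for such an $\iota$. The elements related to a strongly $G$-regular $\gamma_H$ form at most one stable class. We put
\[ O^\fe_{\gamma_H}(f)=\int\Delta(\gamma_H,\gamma)f(\gamma)\,d\mu(\gamma), \]
the integral being taken over this class. The functions $f$ and $f^H$ \emph{match}, and $f^H$ is a \emph{transfer} of $f$, if $\SO_{\gamma_H}(f^H)=O^\fe_{\gamma_H}(f)$ for all strongly $G$-regular $\gamma_H$. The term $\Delta_{IV}$ has been absorbed into $\mu$.

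The factor $\Delta$ is defined up to a constant, through the quotients of its values at two related pairs. Such a quotient is a product of terms $\Delta_I$, $\Delta_{II}$, $\Delta_{III_1}$, $\Delta_{III_2}$ \cite[\S3]{LS87}. The term $\Delta_I$ is the Tate--Nakayama pairing of $s$ with the splitting invariant. The term $\Delta_{III_1}$ is the pairing of $s$ with the class of a torsor under the torus $(S_\scn\times S'_\scn)/Z(G_\scn)$, where $S$ and $S'$ are the tori of the two pairs. To describe it, fix admissible embeddings of $S$ and $S'$ into the quasi-split inner form $G^*$. The torsor consists of the triples $(\psi,\psi',g)$, where $\psi,\psi':G\to G^*$ are isomorphisms in the given inner class extending these embeddings, $g\in G^*_\scn$, and $\psi=\mathrm{Ad}(g)\circ\psi'$. This description remains valid when $Z(G_\scn)$ is not smooth, cf.\ \cite{Dil23}. The term $\Delta_{III_2}$ is the character $\theta$ of $S(k)$ whose parameter is the cocycle $a_S$ defined by
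\[ \xi\circ\xi_{S,H}=a_S\cdot\xi_{S,G}, \]
where $\xi_{S,H}$ and $\xi_{S,G}$ are the $L$-embeddings of ${}^LS$ given by $\chi$-data. In the Lie case this term is omitted and we put $\theta=1$. Thus for fixed $\iota$, $a$-data and $\chi$-data we have in both cases
\begin{equation}\label{eq:tf}
\Delta(\gamma_H,\gamma)=C(\iota)\,\theta(\gamma)\prod_{\alpha\in(R\smallsetminus R_H)/\Gamma}\chi_\alpha(\gamma_\alpha/a_\alpha),\qquad\gamma=\iota(\gamma_H),
\end{equation}
with a constant $C(\iota)$. We always take $\chi_\alpha=1$ for asymmetric $\alpha$. When $p$ is odd we take the $\chi$-data minimally ramified in the sense of \cite[\S4.6]{Kal19}. Then each $\chi_\alpha$ is tamely ramified and $\chi_\alpha^4=1$. This is possible also for a wildly ramified torus, because only quadratic extensions are involved.

\subsection{Review of results in characteristic zero}

In this subsection $k$ has characteristic zero. The first result is the fundamental lemma \cite{Hal95,Wal06,Ngo10}.

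\begin{fct}\label{fct:fl}
Let $G$, $H$ and $\xi$ be unramified, and let $\xi^*$ be the homomorphism of spherical Hecke algebras defined by $\xi$ and the Satake isomorphism. For a suitable normalization of $\Delta$, every spherical function $f$ matches $\xi^*f$.
\end{fct}

The second is the main theorem of \cite[\S1]{Wal97}, made unconditional by \cite{Wal06,Ngo10}. For our slightly more general Lie data one applies it to $\fg_\scn$ and treats the center of $\fg$ as a parameter.

\begin{fct}\label{fct:wal}
Define Fourier transforms on $\fg(k)$ and $\fh(k)$ by one additive character and by non-degenerate invariant forms that agree on $\Lie(T)$. There is an eighth root of unity $w$ such that $\hat f$ matches $w\hat f^H$ whenever $f$ matches $f^H$.
\end{fct}

For the third, let $\epsilon\in\X_G(k)$ be semi-simple with connected centralizer $M$, and let $\epsilon'\in\X_H(k)$ be a semi-simple element with the same image in $\fc_G$, such that the identity component $H'$ of its centralizer is quasi-split. Then $s$ makes $H'$ an endoscopic group of $M$. Since the stabilizer of $\epsilon$ in $\Omega$ is the Weyl group of $M$, the admissible isomorphisms for $(H',M)$ are those admissible isomorphisms for $(H,G)$ that carry $\epsilon'$ to $\epsilon$. Let $\Delta^\flat$ be the Lie algebra transfer factor for $(H',M)$, and $C^\flat(\iota)$ its constant in \eqref{eq:tf}. This constant depends only on the induced datum for $M_\scn$. The following is \cite[Theorem 1.6.A and Lemma 3.5.A]{LS90}; see also \cite[Th\'eor\`eme 3.9]{Wal08}.

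\begin{fct}\label{fct:ls}
There is a constant $c$ such that, for each $\iota$ admissible for $(H',M)$ and each sufficiently small $M$-regular $Y$,
\[ \Delta(\epsilon'\exp Y,\epsilon\exp\iota Y)=c\,\Delta^\flat(Y,\iota Y). \]
In the Lie case the same holds with $\epsilon'+Y$ and $\epsilon+\iota Y$ on the left.
\end{fct}

The Lie case is obtained by applying the group case to $\exp(\lambda^2\epsilon)$ for small $\lambda\in k^\times$.

\subsection{The choice of $L$-embedding}

Multiplying $\xi$ by a cocycle $W_F\to Z(\widehat H)$ multiplies $\Delta$ by a smooth character of $H(F)$. This does not affect the existence of transfers.

\begin{lem}\label{lem:xi}
Let $p$ be odd. After such a modification $\xi$ comes from a finite Galois group, and there is an integer $n_0$, divisible by $4$ and prime to $p$, such that $a_S^{n_0}=1$ for all maximal tori $S$ and all minimally ramified $\chi$-data.
\end{lem}
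\begin{proof}
Extend the pinning of $\widehat G$ to a Chevalley basis and let $\widehat N$ be the group generated by $\widehat T[2]$ and the Tits lifts of Weyl elements. Both $\widehat N$ and $\Gamma$ permute the root vectors up to sign, and $\widehat N\cap\widehat T=\widehat T[2]$. Conjugating $\xi$ by $\widehat T$, we arrange that the pinning of $\widehat H$ consists of vectors of this basis. The Tits lifts for $\widehat H$ then lie in $\widehat N$.

Write $\xi(w)=z(w)n(w)\rtimes w$ with $z(w)\in\widehat T$ and $n(w)\in\widehat N$. Then $c=z^2$ is a well-defined $1$-cocycle. It takes values in $Z(\widehat H)$, because $\xi(w)$ preserves the pinning of $\widehat H$. Multiplying $\xi$ by a cocycle $\zeta$ replaces $c$ by $c\zeta^2$.

For a large finite Galois extension $E/F$ the restriction $c|_{W_E}$ is an unramified homomorphism into the divisible group $(Z(\widehat H)^\Gamma)^\circ$. An unramified $\zeta$ with values in this group makes it trivial. The class of $c$ now has finite order. Since $Z(\widehat H)$ is the product of a divisible and a finite group, a coboundary $\zeta$ makes $c$ itself of finite order. The $p$-primary part of $c$ is the square of a cocycle and can be removed as well.

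The values of $\xi|_{W_F}$ now lie in $\widehat T[n_0]\widehat N\rtimes W_F$ for some $n_0$ as in the statement. The embeddings $\xi_{S,H}$ and $\xi_{S,G}$ of \cite[\S2.6]{LS87} are given on $W_F$ by Tits lifts and by values of the $\chi_\alpha$ inserted into cocharacters. Since $\chi_\alpha^4=1$, they too take values in this group. Hence $a_S$ takes values in $\widehat T[n_0]$.
\end{proof}

\section{Passage from characteristic zero}\label{sec:pass}

\subsection{A henselian ring}\label{sub:ring}

We organize close local fields by means of an ultraproduct. Let $F_0$ be the unramified extension of $\mathbb{Q}_p$ with residue field $\mathbb{F}_q$, and let $F_i=F_0(\varpi_i)$ with $\varpi_i^i=p$, for $i\geq1$. Then $O_{F_i}/\varpi_i^i=O_F/\varpi^i$. Fix a non-principal ultrafilter on the positive integers. \emph{Almost all} $i$ will mean all $i$ in some member of it.

Let $K$ be the ultraproduct of the $F_i$. Let $\cO\subset K$ be the subring of elements represented by sequences $(x_i)$ with $|x_i|$ bounded. It is a coarsening of the henselian valuation ring of $K$, hence a henselian valuation ring with fraction field $K$. Its residue field is $F$, with $(\varpi_i)$ mapping to $\varpi$. We write $x\mapsto\bar x$ for reduction. If $\bar x\neq0$ then $|x_i|=|\bar x|$ for almost all $i$.

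An object of finite presentation over $\cO$ thus gives an object over $F$ and, for almost all $i$, an object over $F_i$. We denote them all by the same letter. We shall use the following properties of henselian rings.

First, a finite Galois extension $E/F$ lifts to a finite \'etale $\cO$-algebra $\cO_E$. For almost all $i$ this gives a Galois extension $E_i/F_i$ with the same group and the same residue field, and $\cO_E$ is the ring of bounded elements in the ultraproduct of the $E_i$. Second, $F$-points of smooth $\cO$-schemes lift. Reductive groups lift \cite[XXIV, 1.21]{SGA3}, and so do their maximal tori, pinnings and admissible isomorphisms. Third, $\mathrm{Br}(\cO)=\mathrm{Br}(F)$. This group is generated by the cyclic algebras formed from unramified extensions and $(\varpi_i)$. Therefore
\begin{equation}\label{eq:br}
\mathrm{inv}_{F_i}(\beta)=\mathrm{inv}_F(\beta)\quad\text{for almost all }i,\qquad\beta\in\mathrm{Br}(\cO),
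\end{equation}
and likewise for finite \'etale extensions of $\cO$.

We fix a lift of $G$ to $\cO$. An endoscopic datum in which $\xi$ comes from a finite Galois group is described in terms of some $\Gal(E/F)=\Gal(E_i/F_i)$. It therefore gives a group $H$ over $\cO$ and endoscopic data over the $F_i$. If $\xi$ is as in Lemma \ref{lem:xi}, the last paragraph of its proof applies over $F_i$ with the same $n_0$.

\subsection{Functions and integrals}

All schemes in this subsection are affine and of finite presentation over $\cO$. For $f\in\Cc(\cX(F))$ there are functions $f_i\in\Cc(\cX(F_i))$ such that, for every $x=(x_i)\in\cX(K)$ and almost all $i$,
\begin{equation}\label{eq:fi}
f_i(x_i)=\begin{cases}f(\bar x),&x\in\cX(\cO),\\0,&\text{otherwise.}\end{cases}
\end{equation}
To construct them, embed $\cX$ in affine $n$-space, extend $f$ to a function on $(\varpi^{-m}O_F/\varpi^mO_F)^n$, and transport it to $F_i$ for $i\geq2m$. Property \eqref{eq:fi} determines $f_i$ for almost all $i$, since two sequences of functions that differ for almost all $i$ differ along some sequence of points. For a compact open $\cU\subset\cX(F)$ we define $\cU_i$ by $1_{\cU_i}=(1_\cU)_i$.

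\begin{lem}\label{lem:ops}
The following operations commute with $f\mapsto f_i$, for almost all $i$.
\begin{enumerate}
\item Pull-back along a finite morphism, and multiplication by the pull-back of a test function along any morphism.
\item Integration along the fibers of a smooth morphism $\cX\to\cY$, with respect to a nowhere vanishing relative volume form.
\item The Fourier transform on a free $\cO$-module with a perfect symmetric form, for suitable additive characters of the $F_i$.
\end{enumerate}
\end{lem}
\begin{proof}
The first point follows from \eqref{eq:fi}, since a $K$-point whose image under a finite morphism is an $\cO$-point is itself an $\cO$-point.

For the second we check \eqref{eq:fi} at $y\in\cY(K)$. This is clear if $y\notin\cY(\cO)$. Otherwise we pass to the fiber and assume $\cY=\mathrm{Spec}\,\cO$. By linearity we may take $f=1_\cU$, where $\cU$ is so small that it lies in an affine open with \'etale coordinates $z$, that $z$ maps $\cU$ bijectively onto a box $\mathcal{B}$, and that the volume form is $u\,dz$ with $|u|$ constant on $\cU$. By Hensel's lemma, $z$ is a bijection between the $\cO$-points reducing into $\cU$ and those reducing into $\mathcal{B}$. So for almost all $i$ it is an \'etale bijection $\cU_i\to\mathcal{B}_i$, and $|u|$ has the same constant value on $\cU_i$. The volumes agree.

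For the third, let the character of $F_i$ agree with that of $F$ on $\varpi^{-m}O_F/\varpi^mO_F$, where $m=\lfloor i/2\rfloor$. The two Fourier transforms are then given by the same finite sums.
\end{proof}

\begin{lem}\label{lem:ineq}
Let $\cY\to\cX$ be finite, $P$ a regular function on $\cY$, and $\cU\subset\cX(F)$ compact open. If $|P|<1$ at all points of $\cY(\bar F)$ above $\cU$, then $|P|<1$ at all points of $\cY(\bar F_i)$ above $\cU_i$, for almost all $i$.
\end{lem}
\begin{proof}
Otherwise there is a sequence of points $y_i$ above $\cU_i$ with $|P(y_i)|\geq1$. It is bounded, by finiteness. Reduce it modulo the sequences that tend to zero along the ultrafilter. We obtain a point above $\cU$, with values in a valued extension of $F$, at which $|P|\geq1$. This point is algebraic over $F$, again by finiteness, and we have a contradiction.
\end{proof}

\subsection{Uniform transfer}\label{sub:unif}

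We assume that $\xi$ comes from a finite Galois group in the group case, and that $G$ is standard in the Lie case. Normalize $\Delta$ to be $1$ at some related pair over $F$. Lift this pair to $\cO$, and normalize the factor $\Delta_i$ over $F_i$ to be $1$ at the lift. If there is no related pair over $F$, normalize $\Delta_i$ to be $1$ at any related pair, should one exist.

\begin{pro}\label{pro:spec}
Let $\gamma_H\in\X_H(\cO)$ have strongly $G$-regular reduction. For all test functions $f$, $f^H$ over $F$ and almost all $i$,
\[ O^\fe_{\gamma_H}(f_i)=O^\fe_{\bar\gamma_H}(f),\qquad\SO_{\gamma_H}(f^H_i)=\SO_{\bar\gamma_H}(f^H). \]
\end{pro}
\begin{proof}
The fiber of $\ch:\X_G\to\fc_G$ over the image of $\gamma_H$ is a closed subscheme $\cX$, smooth over $\cO$. Its points over $F$ and over $F_i$ are the elements related to $\gamma_H$. We claim that for $\gamma\in\cX(\cO)$ we have $\Delta_i(\gamma_H,\gamma)=\Delta(\bar\gamma_H,\bar\gamma)$ for almost all $i$. Granting this, \eqref{eq:fi} shows that $\Delta_i(\gamma_H,-)f_i$ is the function on $\cX(F_i)$ attached to $\Delta(\bar\gamma_H,-)f$. The first identity then follows from Lemma \ref{lem:ops}(2), and the second is the case $G=H$.

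To prove the claim we make all auxiliary choices over $\cO$, both for the given pair and for the base pair. The centralizers are tori over $\cO$. We lift a pinning of $G^*$ and the admissible embeddings into $G^*$. We take $a$-data consisting of units. This is possible also for $p=2$, since the elements of trace zero in a quadratic \'etale extension of a local ring form a free module generated by a unit. We take $\chi$-data of finite order over $F$, and regard them by class field theory as characters of subgroups of a finite group $\Gal(E/F)$. The axioms for $\chi$-data are expressed in this group through conjugation and the transfer homomorphism, so the same characters are $\chi$-data over $F_i$. Enlarge $E$ so that everything splits over it. The cocycle $a_S$ is then one and the same cocycle of $\Gal(E/F)$ for $F$ and for $F_i$.

The splitting invariant and the torsor in $\Delta_{III_1}$ are now defined over $\cO$, and all $\gamma_\alpha/a_\alpha$ are units. Each of the four terms is a product of numbers $\exp(\pm2\pi\sqrt{-1}\,\mathrm{inv}(u\cup v))$, where $u\in H^r(\cO',S')$ for a torus $S'$ over a finite \'etale extension $\cO'$ of $\cO$, and $v\in H^{2-r}(\cO',X^*(S'))$. For $\Delta_I$ and $\Delta_{III_1}$ we have $r=1$, and $v$ comes from $s$. For $\Delta_{II}$ we have $u=\gamma_\alpha/a_\alpha$, and $v$ comes from $\chi_\alpha$. For $\Delta_{III_2}$ we have $u=\gamma$, and $v$ comes from $a_S$. The claim follows from \eqref{eq:br}.
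\end{proof}

\begin{dfn}
A function $f^H\in\Cc(\X_H(F))$ is a \emph{uniform transfer} of $f\in\Cc(\X_G(F))$ if $f_i$ and $f^H_i$ match for almost all $i$.
\end{dfn}

By Proposition \ref{pro:spec}, a uniform transfer is a transfer.

Suppose that $p$ is odd and, in the group case, that $\xi$ is as in Lemma \ref{lem:xi}. Then the values of $\Delta_i$ are roots of unity of order bounded independently of $i$. Indeed, $\chi_\alpha^4=\theta^{n_0}=1$, and the cohomology groups in $\Delta_I$ and $\Delta_{III_1}$ are killed by the degree of a splitting field. A sequence with values in a finite set is constant for almost all $i$. Hence the existence of a uniform transfer does not depend on the related pairs at which the $\Delta_i$ are normalized.

\subsection{The fundamental lemma}

\begin{thm}\label{thm:fl}
Let $F$ be a local field of any positive characteristic, and let $G$, $H$ and $\xi$ be unramified. For a suitable normalization of $\Delta$, every function $f$ in the spherical Hecke algebra of $G(F)$ matches $\xi^*f$.
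\end{thm}
\begin{proof}
Multiplying $\xi$ by an unramified homomorphism into $(Z(\widehat H)^\Gamma)^\circ$ multiplies $\Delta$ and $\xi^*f$ by the same character of $H(F)$. We may therefore assume that $\xi$ comes from a finite unramified extension. The reductive $O_F$-models of $G$ and $H$ come from $\mathbb{F}_q$. We lift them to $O_{F_0}\subset\cO$ and obtain hyperspecial subgroups over all $F_i$.

By \eqref{eq:fi}, the assignment $f\mapsto f_i$ takes the characteristic function of the double coset of $\lambda(\varpi)$ to that of $\lambda(\varpi_i)$, for each cocharacter $\lambda$ of the maximal split torus. The matrix of $\xi^*$ in these bases depends only on $q$ and on the dual data, by Macdonald's formula. Thus $(\xi^*f)_i=\xi^*(f_i)$.

By Fact \ref{fct:fl} there are constants $c_i$ with $\SO_{\gamma_H}((\xi^*f)_i)=c_iO^\fe_{\gamma_H}(f_i)$. Take for $f$ the unit element, and for $\gamma_H$ a lift of a strongly $G$-regular element of $H(O_F)$. Proposition \ref{pro:spec} shows that $c_i$ is a non-zero constant for almost all $i$. A second application of that proposition gives the theorem.
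\end{proof}

\section{Descent}\label{sec:desc}

From now on $p$ is odd. In the group case we assume that $G_\der$ is simply connected and that $\xi$ and $n_0$ are as in Lemma \ref{lem:xi}. In the Lie case we assume that $G$ is standard and put $n_0=4$. In both cases the centralizer in $G$ of a semi-simple element of $\X_G$ is connected. We fix an arbitrary $x\in\X_G(F)$, with semi-simple part $x_s\in\X_G(\bar F)$.

\subsection{Centralizers}\label{sub:cent}

Let $N\equiv1\pmod{n_0}$ be a power of $p$ so large that $\bar\epsilon=x^N$ is semi-simple. In the Lie case $x^N$ denotes the iterated $p$-operation. We have $\bar\epsilon\in\X_G(F)$ and
\begin{equation}\label{eq:frob}
\bar\epsilon_\alpha=((x_s)_\alpha)^N
\end{equation}
for all roots $\alpha$. So the centralizer $M$ of $\bar\epsilon$ is defined over $F$ and equals the centralizer of $x_s$. Moreover $x\in\X_M(F)$. Let $R_M$ be the root system of $M$.

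Choose a maximal $F$-torus $S\subset M$ and lift it to a maximal torus of $G$ over $\cO$. Let $S_1\subset S$ be the smooth subgroup whose character group is $X^*(S)/\Z R_M$ modulo its $p$-power torsion. Then $\bar\epsilon\in\X_{S_1}(F)$, and we lift it to $\epsilon\in\X_{S_1}(\cO)$. The element $\epsilon_\alpha$ is zero for $\alpha\in R_M$ and a unit otherwise. The identity component of the centralizer of $S_1$ is a lift of $M$ to $\cO$, and over $F_i$ it is the centralizer of $\epsilon$.

For semi-simple elements that are not regular we use stable conjugacy in the sense of \cite[\S3]{Kot82}. We write $H^{\epsilon'}$ for the full centralizer of $\epsilon'$ in $H$.

\begin{lem}\label{lem:types}
There are finitely many $\epsilon_j\in\X_H(\cO)$, quasi-split reductive subgroups $H_j\subset H$ over $\cO$, and integers $n_j$, with the following properties for almost all $i$. The $\epsilon_j$ represent the stable classes of semi-simple elements of $\X_H(F_i)$ with the same image in $\fc_G$ as $\epsilon$. The group $H_j$ is the identity component of $H^{\epsilon_j}$, and $n_j=|\pi_0(H^{\epsilon_j})(F_i)|$.
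\end{lem}
\begin{proof}
Let $E$ split $G$, $H$ and $S$. The element $\epsilon$ determines an $\Omega$-orbit $\mathcal{E}\subset\X_T(\cO_E)$. The stabilizer of a point $e\in\mathcal{E}$, and the set of roots with $e_\alpha=0$, are the same over $E$ and over $E_i$.

Over $k=F$ or $F_i$ the stable classes in question are classified by the $\Omega_H$-conjugacy classes of pairs $(e,u)$, where $e\in\mathcal{E}$, $u\in Z^1(\Gamma,\Omega_H)$, and each $u_\sigma\sigma_H$ fixes $e$ and preserves the positive roots of $H$ with $e_\alpha=0$. Here $u_\sigma\sigma_H$ is the Galois action on the universal torus of the connected centralizer. Every pair occurs, because the quasi-split group $H$ has a maximal torus of any given type $u$; see the proof of \cite[Lemma 3.2.2]{Kal19}.

Over $E$ or $E_i$ the cocycle $u$ is a homomorphism into the group of those elements of $\Omega_H$ that fix $e$ and preserve these positive roots. This is the component group of the centralizer of $\bar e$ in $H_{\bar F}$. It is abelian of order prime to $p$ \cite[II.4]{SS70}, and trivial in the Lie case. Let $m$ be the prime-to-$p$ part of $|\Omega|$, and $E'$ the maximal abelian extension of $E$ of exponent $m$. Comparing degrees, we see that $E'_i$ is the maximal abelian extension of $E_i$ of exponent $m$. So the pairs $(e,u)$ are described by the finite group $\Gal(E'/F)=\Gal(E_i'/F_i)$ and are the same for $F$ and $F_i$. The same holds for the component groups with their Galois actions.

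For each class of pairs choose a maximal $F$-torus of type $u$ in $H$ and lift it to $\cO$. The point $e$ becomes an $\cO$-point $\epsilon_j$, and $H_j$ is constructed in the same way as $M$.
\end{proof}

Each $H_j$ is an endoscopic group of $M$, by data that are the same over $F$ and over $F_i$. There is a finite morphism $\fc_{H_j}\to\fc_M$ over $\cO$. We let $\Delta^\flat_{j,i}$ be the Lie algebra transfer factor of this datum over $F_i$, and $C^\flat_{j,i}(\iota)$ its constant.

\subsection{Descent of the transfer factor}

The only point of $\X_S(\bar F)$ above $\ch(x)\in\fc_M(F)$ is $x_s$. By \eqref{eq:frob} there is a compact open neighborhood $\cU\subset\fc_M(F)$ of $\ch(x)$ such that all $t\in\X_S(\bar F)$ above $\cU$ satisfy
\begin{equation}\label{eq:nbhd}
|t_\alpha^N/\epsilon_\alpha-1|<1\quad(\alpha\notin R_M),\qquad|\lambda(t^N\epsilon^{-1})-1|<1\quad(\lambda\in X^*(S)),
\end{equation}
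the second condition being imposed in the group case only. It is enough to impose it on a basis of $X^*(S)$. By Lemma \ref{lem:ineq}, the same inequalities hold above $\cU_i$ for almost all $i$. We are free to shrink $\cU$.

\begin{lem}\label{lem:desc}
There are constants $c_j\neq0$ such that the following holds for almost all $i$. If $\iota$ is admissible for $(H_j,M)$ over $F_i$, and $\delta=\iota(z)$ is strongly regular in $\X_G$ and lies above $\cU_i$, then
\[ \Delta_i(z,\delta)=c_j\,C^\flat_{j,i}(\iota)\prod_{\alpha\in(R_M\smallsetminus R_H)/\Gamma}\chi_\alpha(\delta_\alpha/a_\alpha). \]
In the Lie case the right side is $c_j\Delta^\flat_{j,i}(z,\delta)$.
\end{lem}
\begin{proof}
Insert \eqref{eq:tf} into both sides of Fact \ref{fct:ls} and let $Y$ tend to zero. The terms indexed by $R_M$ cancel, and we obtain
\[ C(\iota)\,\theta(\epsilon)\prod_{\alpha\in(R\smallsetminus(R_M\cup R_H))/\Gamma}\chi_\alpha(\epsilon_\alpha/a_\alpha)=c\,C^\flat_{j,i}(\iota). \]
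The constant $c$ is independent of $\iota$. As a quotient of two transfer factors it is a root of unity of bounded order, so it equals some $c_j$ for almost all $i$.

It remains to see that $\epsilon$ can be replaced by $\delta$ on the left. For $\alpha\notin R_M$ we have
\[ \chi_\alpha(\delta_\alpha)=\chi_\alpha(\delta_\alpha^N)=\chi_\alpha(\epsilon_\alpha), \]
first because $N\equiv1\pmod4$, and then because of \eqref{eq:nbhd} and the tameness of $\chi_\alpha$. In the group case we have likewise $\theta(\delta)=\theta(\delta^N)=\theta(\epsilon)$. Indeed, $\theta^{n_0}=1$, and $\delta^N\epsilon^{-1}$ is topologically unipotent by \eqref{eq:nbhd}, so it is killed by every smooth character of order prime to $p$.
\end{proof}

\subsection{Descent of orbital integrals}

\begin{pro}\label{pro:desc}
Let $\cW\subset\X_M(F)$ be an open neighborhood of $x$ lying above $\cU$. Assume that for each $\phi\in\Cc(\cW)$ and each $j$ there is $\phi^j\in\Cc(\X_{H_j}(F))$ such that, for almost all $i$ and all strongly $G$-regular $z\in\X_{H_j}(F_i)$,
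\begin{equation}\label{eq:hyp}
\SO_z(\phi^j_i)=\int\Delta_i(z,\delta)\phi_i(\delta)\,d\mu(\delta),
\end{equation}
where $\delta$ runs over the elements of $\X_M(F_i)$ related to $z$ for $(H_j,M)$. Then the $G_\scn(F)$-conjugates of $\cW$ form an open neighborhood of $x$ in $\X_G(F)$, and every test function $f$ supported there has a uniform transfer.
\end{pro}
\begin{proof}
The conjugation map $G_\scn\times\X_M\to\X_G$ is smooth at the points $(g,\delta)$ with $\prod_{\alpha\notin R_M}\delta_\alpha\neq0$. This gives the first assertion, and shows that $f$ is the push-forward of some $h\in\Cc(G_\scn(F)\times\cW)$. Put $\phi(\delta)=\int h(g,\delta)dg$. By Lemma \ref{lem:ops} the same relations hold between $f_i$, $h_i$ and $\phi_i$.

Let $k=F_i$. By \eqref{eq:nbhd}, $|D_G/D_M|^{1/2}$ has a constant value $d$ above $\cU_i$, independent of $i$. For a strongly regular stable class $\mathcal{C}\subset\X_G(k)$ and a $G_\scn(k)$-invariant function $A$ on it we have Harish-Chandra's descent formula
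\begin{equation}\label{eq:hc}
\int_{\mathcal{C}}Af_i\,d\mu=d^{-1}\sum_{\mathcal{C}'}\int_{\mathcal{C}'}A\phi_i\,d\mu,
\end{equation}
where $\mathcal{C}'$ runs over the stable classes of $\X_M(k)$ contained in $\mathcal{C}$. To obtain it, extend $A$ to an invariant locally constant function supported near $\mathcal{C}$, and apply the Weyl integration formula to both sides of $\int_{\X_G(k)}Af_i=\int_{\X_M(k)}A\phi_i$.

We may cut off $\phi^j$ so that it is supported above $\cU$, without affecting \eqref{eq:hyp}. Choose $\beta\in\Cc(H(F))$ of integral $1$, and let $f^j$ be the push-forward of $\beta\otimes\phi^j$ along $H\times\X_{H_j}\to\X_H$. The formula \eqref{eq:hc} for $H$ gives
\begin{equation}\label{eq:hch}
\SO_{\gamma_H}(f^j_i)=d_j^{-1}\sum_z\SO_z(\phi^j_i),
\end{equation}
with a constant $d_j$. Here $z$ runs over the stable classes of $\X_{H_j}(k)$ contained in that of $\gamma_H$. We claim that
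\[ f^H=\sum_j\frac{d_j}{d\,n_j}f^j \]
is a uniform transfer of $f$.

Fix a strongly $G$-regular $\gamma_H\in\X_H(k)$, with centralizer $S_H$. In view of \eqref{eq:hyp}, \eqref{eq:hc} and \eqref{eq:hch} we must show the following. If $\delta\in\X_M(k)$ is related to $\gamma_H$, then there is exactly one $j$ such that $\delta$ is related for $(H_j,M)$ to some class $z$ in \eqref{eq:hch}, and there are exactly $n_j$ such classes.

Let $\iota$ be the unique admissible isomorphism with $\iota(\gamma_H)=\delta$, and put $\epsilon'=\iota^{-1}(\epsilon)$. A rational element $z=\mathrm{Ad}(g)\gamma_H$, with $g\in H(\bar k)$, lies in $\X_{H_j}$ and is related to $\delta$ for $(H_j,M)$ precisely when $\mathrm{Ad}(g)\epsilon'=\epsilon_j$. This forces $\epsilon_j$ to be stably conjugate to $\epsilon'$, which determines $j$. For this $j$ there is a $g$ that carries $\epsilon'$ to $\epsilon_j$ and is an inner twist of the connected centralizers. Since $H_j$ is quasi-split, $S_H$ transfers to it, so we can modify $g$ by $H_j(\bar k)$ to make $\mathrm{Ad}(g)\gamma_H$ rational.

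Any other solution is $ag$ with $a\in H^{\epsilon_j}(\bar k)$, and the image of $a$ in $\pi_0(H^{\epsilon_j})$ is rational. Every rational component occurs, again because tori transfer to the quasi-split group $H_j$. Since $\gamma_H$ is strongly regular, two solutions give stably conjugate elements of $\X_{H_j}(k)$ if and only if they lie in the same coset of $H_j$. There are thus $n_j$ classes.
\end{proof}

\section{Lie algebras}\label{sec:lie}

In this section $G$ is standard, and $\fe$ is an endoscopic datum for $G_\scn$. Fourier transforms on $\fg$ and $\fh$ are defined by the forms of Fact \ref{fct:std}.

\subsection{Elements with central semi-simple part}

Let $\cN$ be the set of nilpotent elements of $\fg(F)$, and let $\cN_Z$ be the set of elements whose semi-simple part is central. The latter is the preimage of a closed subset of $\fc_G(F)$. Put $\fz_0=\fz\cap\fg_\der$.

Over $\bar F$ an element of $\cN_Z$ lies in $\fz+\fg_\der$. Hence, by Fact \ref{fct:std},
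\begin{equation}\label{eq:perp}
\cN_Z\subset\fz_0^\perp.
\end{equation}
If $\fz_0=0$, then $\fg=\fz\oplus\fg_\der$ is an orthogonal decomposition, over $F$ and over $\cO$, and $\cN_Z=\fz(F)\times\cN$. In that case $G_\scn$ has no geometric factor $\mathrm{SL}_m$ with $p\mid m$, so $p$ is very good for it.

\begin{lem}\label{lem:hom}
Assume $\fz_0=0$ and $n=\dim\fg_\der>0$. For $f\in\Cc(\fg_\der(F))$ put $(\tau f)(X)=f(\varpi^2X)$, and let $P(\tau)=\prod_{0\leq r<n}(\tau-q^r)$. Then $P(\tau)f$ is the sum of a function vanishing on $\cN$ and of functions $f'\circ\mathrm{Ad}(g)-f'$ with $g\in G_\scn(F)$.
\end{lem}
\begin{proof}
We must show that $P(\tau)$ kills the $G_\scn(F)$-coinvariants of $\Cc(\cN)$. Let $\cN_r$ be the set of elements of $\cN$ whose geometric orbit has dimension $r$. Then $\Cc(\cN)$ has a $\tau$-stable filtration with quotients $\Cc(\cN_r)$, $r<n$. It is enough to show that $\tau$ acts by $q^r$ on the coinvariants of $\Cc(\cN_r)$.

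Since $p$ is very good, there are finitely many geometric nilpotent orbits and they are separable \cite[\S2]{Jan04}. So every $G_\scn(F)$-orbit in $\cN_r$ is open, and carries the symplectic form $([A,X],[A',X])\mapsto B(X,[A,A'])$. The coinvariants of the orbit are one-dimensional and are detected by the Liouville measure. The orbit is stable under multiplication by $\varpi^2$, because its elements have associated cocharacters defined over $F$ \cite[Theorem 26]{McN04}. This multiplication scales the symplectic form by $\varpi^2$ and the measure by $q^{-r}$. Hence $\int\tau f=q^r\int f$.
\end{proof}

\subsection{Existence of the transfer}

\begin{thm}\label{thm:lie}
Every $f\in\Cc(\fg(F))$ has a uniform transfer $f^H\in\Cc(\fh(F))$.
\end{thm}
\begin{proof}
We use induction on $\dim G$, the case of a torus being trivial. Let $\mathcal{T}$ be the space of functions that have a uniform transfer. It contains $f\circ\mathrm{Ad}(g)-f$ for $g\in G_\scn(F)$, with transfer $0$. It is stable under multiplication by $\eta\circ\ch$ for $\eta\in\Cc(\fc_G(F))$. It is stable under the Fourier transform, by Fact \ref{fct:wal} and Lemma \ref{lem:ops}(3), since the root of unity $w$ is the same for almost all $i$.

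Let $x\in\fg(F)\smallsetminus\cN_Z$. The group $M$ of Subsection \ref{sub:cent} is standard and of smaller dimension. By the induction hypothesis and Lemma \ref{lem:desc}, the assumption of Proposition \ref{pro:desc} holds. So $\mathcal{T}$ contains all functions supported near $x$, and therefore all functions vanishing on $\cN_Z$.

Let $\mathcal{D}$ be the annihilator of $\mathcal{T}$ in the linear dual of $\Cc(\fg(F))$. We must show $\mathcal{D}=0$. We have seen that $\mathcal{D}$ consists of $G_\scn(F)$-invariant distributions supported on $\cN_Z$, and that it is stable under the Fourier transform and under multiplication by $\eta\circ\ch$.

Suppose $\fz_0\neq0$. For $\nu\in\mathcal{D}$ the distribution $\hat\nu$ is supported on $\fz_0^\perp$, by \eqref{eq:perp}. So $\nu$ is invariant under translation by $\fz_0(F)$. Apply this to $(\eta\circ\ch)\nu$. Its support is a union of cosets of $\fz_0(F)$, and has bounded image in $\fc_G(F)$. But each coset has unbounded image, because $\Lie(T)\to\fc_G$ is finite. Hence $(\eta\circ\ch)\nu=0$ for all $\eta$, and $\nu=0$.

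Suppose $\fz_0=0$. For $\nu\in\mathcal{D}$ and $h\in\Cc(\fz(F))$, define a distribution on $\fg_\der(F)$ by $\nu_h(f)=\nu(h\otimes f)$. Both $\nu_h$ and its Fourier transform are supported on $\cN$, on which the quadratic form $B(X,X)$ vanishes. In the Weil representation attached to this form, $\nu_h$ is therefore fixed by the upper and the lower unipotent subgroups of $\mathrm{SL}_2(F)$. The matrix $\mathrm{diag}(\varpi^2,\varpi^{-2})$ is a product of elements of these subgroups, and it acts by $q^{-n}\tau$ up to a scalar of absolute value $1$. Hence $\nu_h\circ\tau=uq^n\nu_h$ with $|u|=1$. On the other hand $\nu_h\circ P(\tau)=0$ by Lemma \ref{lem:hom}. Since $P(uq^n)\neq0$, we get $\nu_h=0$, and so $\nu=0$.
\end{proof}

\subsection{The Fourier transform}

A transfer is determined only up to functions with vanishing stable orbital integrals. Call $f$ \emph{null} if all $\SO_X(f)$ vanish, and \emph{uniformly null} if $f_i$ is null for almost all $i$. Uniformly null functions are preserved by the Fourier transform, by Fact \ref{fct:wal}.

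\begin{pro}\label{pro:null}
If $G$ is standard and quasi-split, every null function on $\fg(F)$ is uniformly null.
\end{pro}
\begin{proof}
We use induction on $\dim G$, the case of a torus being trivial. Let $f$ be null.

Assume first that $f$ vanishes on $\cN_Z$. By a partition of unity on $\fc_G(F)$ it is enough to treat the part of $f$ above a small neighborhood of a point $y$ whose fiber is disjoint from $\cN_Z$. This part is a finite sum of functions supported near points $x$ of the fiber. We apply Section \ref{sec:desc} to each of them, with $H=G$ and a common $N$. Lemma \ref{lem:types} gives a single element $\epsilon_j$, and $M^*=H_j$ is the quasi-split inner form of all the groups $M$ that occur. Their centers are identified with that of $M^*$, so we can choose the lifts $\epsilon$ in such a way that $\epsilon_j$ is the same for all $x$. All the $x_s$ then give the same point $y^*\in\fc_{M^*}(F)$.

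Theorem \ref{thm:lie} and the proof of Proposition \ref{pro:desc} produce $\phi^*\in\Cc(\fm^*(F))$, supported above a small neighborhood of $y^*$, with
\[ \SO_X(f_i)=\sum_z\SO_z(\phi^*_i) \]
for almost all $i$ and all regular $X$. Here $z$ runs over the stable classes of $\fm^*(F_i)$ in that of $X$. Take for $X$ the lift of a $G$-regular element of $\fm^*(F)$ above this neighborhood. Since $\fc_{M^*}\to\fc_G$ is \'etale at $y^*$, only $z=X$ contributes. Proposition \ref{pro:spec} shows that $\phi^*$ is null. By induction it is uniformly null, and then so is $f$.

Now let $f$ be any null function, and suppose $\fz_0\neq0$. Let $\psi$ be the additive character. For $Z\in\fz_0(F)$ the function $(\psi(B(Z,-))-1)f$ is null and vanishes on $\cN_Z$, so it is uniformly null. The same is then true of its Fourier transform $\hat f(-+Z)-\hat f$. Choose a compact open subset of $\fc_G(F)$ above which $\hat f$ is supported, and take $Z$ so large that $\hat f(-+Z)$ vanishes above it. Cutting off, we see that $\hat f$ is uniformly null. Hence so is $f$.

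Suppose finally $\fz_0=0$, and let $\tau$ act on the variable in $\fg_\der$. The function $P(\tau)f$ is null. By Lemma \ref{lem:hom} and the first part of the proof it is uniformly null. Thus for almost all $i$, all $Z\in\fz(F_i)$ and all regular $X\in\fg_\der(F_i)$, the sequence
\[ m\mapsto|D_G(\varpi_i^{2m}X)|^{-1/2}\,\SO_{Z+\varpi_i^{2m}X}(f_i),\qquad m\in\Z, \]
satisfies the linear recursion given by the monic polynomial $P$. It vanishes for $m\ll0$, since $f_i$ has compact support. So it vanishes identically.
\end{proof}

\begin{thm}\label{thm:fourier}
Let $G$ be standard. Every transfer of $f\in\Cc(\fg(F))$ is uniform. There is an eighth root of unity $w$ such that $\hat f$ matches $w\hat f^H$ whenever $f$ matches $f^H$.
\end{thm}
\begin{proof}
A transfer differs from the uniform transfer of Theorem \ref{thm:lie} by a null function on $\fh(F)$. This function is uniformly null by Proposition \ref{pro:null}. The second assertion now follows from Fact \ref{fct:wal}, Lemma \ref{lem:ops}(3) and Proposition \ref{pro:spec}.
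\end{proof}

\section{Groups}\label{sec:grp}

We return to the group case of Section \ref{sec:desc}, with its notation $x$, $N$, $M$, $H_j$, $\cU$. We assume that $p$ is good for $M$.

\subsection{A substitute for the logarithm}

The group $M$ need not be standard, and we first replace it by one that is. Write $M_\ad=\prod_l\mathrm{Res}_{L_l/F}M_l$, with $L_l/F$ finite separable and $M_l$ absolutely simple. If $M_l$ is of type $A_{m-1}$, let $\tilde M_l$ be the corresponding form of $\GL_m$. Otherwise let $\tilde M_l$ be the simply connected cover of $M_l$. Then $\tilde M=\prod_l\mathrm{Res}_{L_l/F}\tilde M_l$ is standard, and we take $B$ to be the trace form on the factors of type $A$.

The center $C$ of $\tilde M$ is smooth, and $H^1(F,C)$ is killed by an integer prime to $p$. The image of $x$ in $M_\ad(F)$ has order dividing $N$, so it lifts to some $\tilde x\in\tilde M(F)$. The semi-simple part $\zeta=(\zeta_l)$ of $\tilde x$ lies in $C(\bar F)$, and $\zeta^N=\tilde x^N\in C(F)$. On a factor not of type $A$ the center is \'etale, so $\zeta_l$ is rational. Multiplying $\tilde x$ by an element of $C(F)$, we arrange that $\zeta_l=1$ on these factors, and that $\zeta_l+\zeta_l^{-1}\neq0$ on the factors of type $A$. Put
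\[ v_l=\Bigl(\frac{\zeta_l+\zeta_l^{-1}}{2}\Bigr)^N\in L_l^\times \]
in type $A$, and $v_l=1$ otherwise. We lift $\tilde M$ and the units $v_l$ to $\cO$.

We next choose an invariant regular function $\Phi_l$ on each $\tilde M_l$. In type $A$ we take $\Phi_l(g)=(\mathrm{tr}\,g+\mathrm{tr}\,g^{-1})/2v_l$. In the other types we require that its restriction to the maximal torus have differential $0$ and Hessian $b$ at the identity. Over a splitting field, a unit multiple of the character of the standard representation has this property in types $B$, $C$, $D$. In the exceptional types a unit multiple of the adjoint character has it, because the Killing form is $8$, $18$, $24$, $36$ or $60$ times the basic form and $p$ is good. To descend such a function, multiply it by an element of trace $1$ and sum over the Galois group.

Let $\Phi=\sum_l\mathrm{tr}_{L_l/F}\Phi_l$, a function on $\tilde M$ over $\cO$. Define $\ell:\tilde M\to\tilde\fm$ by
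\[ B(\ell(g),X)=(X\Phi)(g), \]
with $X$ acting as a left invariant vector field. This map is equivariant for conjugation. In type $A$ it is $g\mapsto(g-g^{-1})/2v_l$.

Let $\tilde T$ be the universal torus of $\tilde M$. The endoscopic datum $H_j$ of $M$ induces one of $M_\scn$, and so defines a standard group $\tilde H_j$ with torus $\tilde T$, as in Subsection \ref{sub:def}. We have $\tilde H_j/C=H_j/Z(M)$. The restriction of $\Phi$ to $\tilde T$ is Weyl invariant, hence extends to an invariant function on $\tilde H_j$. The same construction gives $\ell_j:\tilde H_j\to\tilde\fh_j$. The maps $\ell$ and $\ell_j$ restrict to the same map $\tilde T\to\Lie(\tilde T)$.

\begin{lem}\label{lem:log}
\begin{enumerate}
\item There are regular functions $\rho_\alpha$ on $\tilde T$ with $d\alpha(\ell(t))=\rho_\alpha(t)(\alpha(t)-1)$. If $\alpha$ belongs to the factor $l$, then $\rho_\alpha(\zeta)^N=v_l^{1-N}$.
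\item Let $\fc^\circ\subset\fc_{\tilde M}$ be the open subscheme on which $\prod_\alpha\rho_\alpha$ is invertible. The morphism $(\ell,\ch):\tilde M\to\tilde\fm\times\fc_{\tilde M}$ is finite over $\tilde\fm\times\fc^\circ$. The same holds for $\ell_j$.
\item For a sufficiently small compact open neighborhood $\tilde\cU\subset\fc^\circ(F)$ of $\ch(\tilde x)$, the map $\ell$ is injective on the part of $\tilde M(F)$ above $\tilde\cU$.
\end{enumerate}
\end{lem}
\begin{proof}
The differential of $\ell$ at $t\in\tilde T$ commutes with $\tilde T$, so it acts on the root space of $\alpha$ by a regular function $m_\alpha(t)$. Differentiating the equivariance of $\ell$ gives $m_\alpha(t)(1-\alpha(t)^{-1})=d\alpha(\ell(t))$. We put $\rho_\alpha=m_\alpha/\alpha$. At $\zeta$ the differential of $\ell$ on $\tilde T$ is the scalar $(\zeta_l+\zeta_l^{-1})/2v_l$ on a factor of type $A$, and the identity on the other factors. Comparing linear terms at $\zeta$ shows that $\rho_\alpha(\zeta)$ is this scalar. The first point follows.

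For the second point it is enough to check properness, since the morphism is affine. Let $A$ be a valuation ring over $\cO$ with algebraically closed fraction field, and let $g$ be a point of $\tilde M$ over that field with $\ell(g)\in\tilde\fm(A)$ and $\ch(g)\in\fc^\circ(A)$. The flag variety is proper, so after conjugating by $\tilde M(A)$ we have $g=tu$ in a fixed Borel subgroup $\tilde TU$. Then $t\in\tilde T(A)$ and all $m_\alpha(t)$ are units. Contracting $U$ by a dominant cocharacter, we see that $u\mapsto\ell(tu)-\ell(t)$ is a $\tilde T$-equivariant morphism $U\to\Lie(U)$ over $A$. Its $\alpha$-coordinate is $m_\alpha(t)u_\alpha$ plus a polynomial in the coordinates of smaller height. So it is an isomorphism over $A$, and $u\in U(A)$. The same argument applies to $\ell_j$.

For the third point, the Jacobian of $\ell$ is an invariant function that does not vanish at $\zeta$. We choose $\tilde\cU$ so that $\ell$ is \'etale above $\tilde\cU$, and injective on the points of $\tilde T(\bar F)$ above $\tilde\cU$, all of which are close to $\zeta$. Suppose that two distinct $F$-points above $\tilde\cU$ have the same image. Since $\ell$ is open there, we can move them so that their common image $X$ is regular semi-simple. Both points centralize $X$, so they lie in one maximal torus. This contradicts the choice of $\tilde\cU$.
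\end{proof}

We shrink $\tilde\cU$ so that $|\rho_\alpha(t)^Nv_l^{N-1}-1|<1$ for all $t\in\tilde T(\bar F)$ above it and all $\alpha$. By Lemma \ref{lem:ineq} the same holds above $\tilde\cU_i$. Thus $|\rho_\alpha|$ is constant there. Moreover, for a strongly regular $\tilde\delta\in\tilde M(F_i)$ above $\tilde\cU_i$ we have
\begin{equation}\label{eq:rho}
\chi_\alpha(\rho_\alpha(\tilde\delta))=\chi_\alpha(\rho_\alpha(\tilde\delta)^N)=\chi_\alpha(v_l)^{1-N}=1.
\end{equation}
Here we use that the field of definition of $\alpha$ contains the field of definition of its simple factor, and hence $v_l$.

\subsection{The transfer conjecture}

\begin{thm}\label{thm:main}
Let $F$ be a local field of odd characteristic $p$, let $G$ be a connected reductive $F$-group, and let $\fe$ be an endoscopic datum for $G$. If $p$ is good for $G$, then every $f\in\Cc(G(F))$ has a transfer. More generally, $f$ has a transfer if $p$ is good for the connected centralizer of $x_s$ for all $x$ in the support of $f$.
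\end{thm}
\begin{proof}
A prime that is good for $G$ is good for these centralizers, so it is enough to prove the second statement. By Section \ref{sec:tf} we may assume that $G_\der$ is simply connected and that $\xi$ is as in Lemma \ref{lem:xi}. We shall produce a uniform transfer. By a partition of unity it is enough to verify the assumption of Proposition \ref{pro:desc} at each $x$ in the support of $f$.

Consider the $\cO$-schemes
\[ \mathcal{Z}=M\times_{M_\ad}\tilde M,\qquad\mathcal{Z}_j=H_j\times_{H_j/Z(M)}\tilde H_j. \]
They are $C$-torsors over $M$ and $H_j$, hence smooth over them. We integrate along their fibers using one invariant volume form on $C$. Let $\mathcal{Z}'\subset\mathcal{Z}(F)$ be the set of points above $\cU\times\tilde\cU$, and let $\cW$ be its image in $M(F)$. This is an open neighborhood of $x$, and each $\phi\in\Cc(\cW)$ is the push-forward of some $\tilde\phi\in\Cc(\mathcal{Z}')$.

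The map $M\to M_\ad\times M/M_\der$ is an isogeny, and its second component factors through $\fc_M$. Together with Lemma \ref{lem:log}(2) this shows that
\begin{equation}\label{eq:fin}
\mathcal{Z}\to\fc_M\times\fc_{\tilde M}\times\tilde\fm,\qquad(\delta,\tilde\delta)\mapsto(\ch(\delta),\ch(\tilde\delta),\ell(\tilde\delta))
\end{equation}
is finite over $\fc^\circ$. The same holds for the analogous map on $\mathcal{Z}_j$.

For small $\cU$ the map \eqref{eq:fin} is injective on $\mathcal{Z}'$, even after omitting the middle coordinate. Indeed, $\ell(\tilde\delta)$ determines $\tilde\delta$ by Lemma \ref{lem:log}(3), and hence determines $\delta$ up to a central element $c$. The equation $\ch(\delta c)=\ch(\delta)$ gives $c=\omega(t)t^{-1}$ for a Weyl element $\omega$ of $M$ and some $t$ close to $x_s$. So $c$ is close to $1$ and lies in the finite center of $M_\der$, and therefore $c=1$.

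We thus have a closed embedding of $\mathcal{Z}'$ into $\cU\times\tilde\fm(F)$. It follows that $\tilde\phi$ is a finite sum of functions
\[ \eta(\ch(\delta))\,1_{\tilde\cU}(\ch(\tilde\delta))\,h(\ell(\tilde\delta)),\qquad\eta\in\Cc(\cU),\quad h\in\Cc(\tilde\fm(F)). \]
We may assume that it is one such function. By Theorem \ref{thm:lie}, $h$ has a uniform transfer $h^j\in\Cc(\tilde\fh_j(F))$. Put
\[ \tilde\phi^j(z,\tilde z)=\eta(\ch(z))\,1_{\tilde\cU}(\ch(\tilde z))\,h^j(\ell_j(\tilde z)), \]
where $\ch$ now denotes the maps to $\fc_M$ and $\fc_{\tilde M}$. By finiteness this is a test function on $\mathcal{Z}_j(F)$. Let $\phi^j$ be its push-forward to $H_j(F)$. By Lemma \ref{lem:ops}, the functions $\phi_i$ and $\phi^j_i$ are obtained from $\eta_i$, $\tilde\cU_i$, $h_i$ and $h^j_i$ by the same formulas.

Let $z\in H_j(F_i)$ be strongly $G$-regular and above $\cU_i$, and let $\tilde z\in\tilde H_j(F_i)$ be a point above $\tilde\cU_i$ with $(z,\tilde z)\in\mathcal{Z}_j$. By Lemma \ref{lem:log}(1) the element $Y=\ell_j(\tilde z)$ is $\tilde M$-regular. The elements $\delta$ related to $z$ and the elements $X$ related to $Y$ are both parameterized by the admissible isomorphisms $\iota$ from the centralizer of $z$ into $M$. Namely, $\delta=\iota(z)$ and $X=\iota(Y)=\ell(\tilde\delta)$, where $\tilde\delta=\iota(\tilde z)$. Lemma \ref{lem:desc} and \eqref{eq:rho} give
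\[ \Delta_i(z,\delta)=c_j\,C^\flat_{j,i}(\iota)\prod_{\alpha\in(R_M\smallsetminus R_H)/\Gamma}\chi_\alpha(d\alpha(X)/a_\alpha)=c_j\,\Delta^\flat_{j,i}(Y,X). \]
Under $\delta\mapsto X$ the measures $\mu$ differ by the constant $\prod_{\alpha\in R_M}|\rho_\alpha|^{1/2}$. For fixed $\iota$, the map $\tilde z\mapsto\tilde\delta$ identifies the fiber of $\mathcal{Z}_j$ over $z$ with the fiber of $\mathcal{Z}$ over $\delta$. The right side of \eqref{eq:hyp} is therefore a non-zero constant times
\[ \eta_i(\ch(z))\int1_{\tilde\cU_i}(\ch(\tilde z))\int\Delta^\flat_{j,i}(\ell_j(\tilde z),X)\,h_i(X)\,d\mu(X)\,d\tilde z, \]
where $\tilde z$ runs over the fiber above $z$. The inner integral equals $\SO_{\ell_j(\tilde z)}(h^j_i)$. The same computation in $H_j$ shows that the resulting expression is a non-zero constant times $\SO_z(\phi^j_i)$. Neither constant depends on $z$ or on $i$. After rescaling $\phi^j$ we obtain \eqref{eq:hyp}, both sides of which vanish when $z$ is not above $\cU_i$.

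Proposition \ref{pro:desc} now gives a uniform transfer, and by Proposition \ref{pro:spec} it is a transfer over $F$.
\end{proof}

\end{document}
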